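\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\tN}{\widetilde N}
\newcommand{\uJ}{\underline J}
\newcommand{\oJ}{\overline J}
\newcommand{\ud}{\underline\delta}

\begin{document}

\title{Density estimation and Gaussian white noise: the Le Cam distance for arbitrary smoothness, dimension and density size}
\author{Claude}
\date{Autonomous unpublished manuscript}
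\maketitle

\begin{abstract}
\noindent We determine the order of both Le Cam deficiencies between density estimation on $[0,1]^d$ and Gaussian white noise over flat H\"older classes. The result holds for every smoothness index $\beta$ and every dimension $d$, without logarithmic factors and without a lower bound on the densities. In particular, Nussbaum's equivalence theorem holds in dimension $d$ exactly when $\beta>d/2$. For small densities, the lower bound $0.007$ of Ray and Schmidt-Hieber can be replaced by any number below one, for both deficiencies, but not by one.
\end{abstract}

\paragraph{AMS 2010 Subject Classification:}
Primary 62B15; secondary 60F05, 62G07, 62G20.

\paragraph{Keywords:} Asymptotic equivalence; density estimation; Gaussian white noise model; Poisson process; coupling; small densities.

\section{Introduction}

Suppose that $n$ independent observations are drawn from an unknown density $f$ on $[0,1]^d$. The Gaussian counterpart of this experiment is the white noise model
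\begin{align}
	dY(x)=2\sqrt{f(x)}\,dx+n^{-1/2}\,dW(x),\qquad x\in[0,1]^d,
	\label{eq.GWN}
\end{align}
with $W$ a Brownian sheet. For $d=1$, Nussbaum \cite{nussbaum} proved that the two experiments are asymptotically equivalent over H\"older balls of smoothness $\beta>1/2$ if the densities have a common positive lower bound. Brown and Zhang \cite{brownzhang} showed that the smoothness condition is needed. Explicit transformations between the models were given in \cite{carter,bclz}.

Ray and Schmidt-Hieber \cite{RSsmall} showed that some lower bound on the densities is needed too. If the parameter space contains a neighbourhood of a density that drops to the level $n^{-\beta/(\beta+1)}$, then the deficiency of density estimation with respect to \eqref{eq.GWN} is at least $0.007+o(1)$. In \cite{RSrate}, the same authors found the order of the Le Cam distance under the three restrictions
\begin{align}
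	d=1,\qquad \tfrac12<\beta\le1,\qquad \inf_f\inf_x f(x)\gg n^{-\frac{\beta}{\beta+1}}\log^8n.
	\label{eq.restr}
\end{align}
Their upper bound depends on the Haar basis. They point out that it does not extend to $\beta>1$, nor to $d>1$, where equivalence is expected for $\beta>d/2$. For regression with Gaussian errors, the corresponding multivariate result is due to Rei\ss\ \cite{reiss}. To our knowledge, \cite{RSrate,RSsmall} contain the best available bounds for density estimation.

In this article we remove all three restrictions in \eqref{eq.restr}. In the function classes of \cite{RSrate,RSsmall}, and for parameter spaces $\Theta$ with a sufficiently large interior, both squared deficiencies are of the order
\begin{align}
	1\wedge n^{\frac{d-2\beta}{2\beta+d}}\sup_{f\in\Theta}\int_{[0,1]^d} f(x)^{-\frac{2\beta+3d}{2\beta+d}}\,dx .
	\label{eq.rate}
\end{align}
For $\beta>d/2$, this identifies $n^{-\beta/(\beta+d)}$ as the exact threshold for small densities. Equivalence fails at this level and can hold at every level of larger order.

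We also study how large the deficiencies are when they do not vanish. In the main theorem of \cite{RSsmall}, the constant $0.007$ can be raised to any number below one, and the bound then holds in both directions. Over a full ball of sufficiently large radius, both deficiencies tend to their largest possible value, one.

The main new tool is a coupling of a Poisson process with white noise. Its error on any fixed function of smoothness $\beta>d/2$ is bounded independently of the intensity. It takes the place of the quantile couplings in \cite{bclz,nussbaum,RSrate}. The earlier ideas on which the proofs draw are identified at the end of the next section.

\section{Main results}

\subsection*{Basic notation and definitions}

Let $\|P-P'\|_{\TV}=\sup_A|P(A)-P'(A)|$ and $\KL(P,P')=\int\log(dP/dP')\,dP$. For experiments $\mE=(P_f:f\in\Theta)$ and $\mE'=(P'_f:f\in\Theta)$ on Polish spaces, the deficiency is
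\[
	\delta(\mE,\mE')=\inf_{\sM}\sup_{f\in\Theta}\|\sM P_f-P'_f\|_{\TV},
\]
where $\sM$ runs over Markov kernels. It satisfies the triangle inequality and increases with $\Theta$. For any prior and any loss with values in $[0,1]$, the Bayes risk in $\mE$ exceeds that in $\mE'$ by at most $\delta(\mE,\mE')$; see \cite{lecam}.

We write $\mE_n^D(\Theta)$ for density estimation, $\mE_n^G(\Theta)$ for the model \eqref{eq.GWN}, and $\mE_n^P(\Theta)$ for the observation of a Poisson process with intensity $nf$. In the last two, $n$ need not be an integer. The smaller and the larger of the two numbers
\[
	\delta\big(\mE_n^D(\Theta),\mE_n^G(\Theta)\big),\qquad \delta\big(\mE_n^G(\Theta),\mE_n^D(\Theta)\big)
\]
are denoted by $\ud_n(\Theta)$ and $\Delta_n(\Theta)$. Thus $\Delta_n$ is the Le Cam distance, and asymptotic equivalence over $\Theta_n$ means $\Delta_n(\Theta_n)\to0$.

For a vector, $|\cdot|$ is the maximum norm, while $|j|$ is the order of a multi-index $j$. For a random variable, $\|\cdot\|_p$ is the $L^p$-norm.

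\subsection*{Function spaces}

Let $\lfloor\beta\rfloor$ be the integer with $\beta-1\le\lfloor\beta\rfloor<\beta$. For functions on $[0,1]^d$, put
\begin{gather*}
	|f|_{\mC^\beta}=\max_{|j|=\lfloor\beta\rfloor}\sup_{x\ne y}\frac{|\partial^jf(x)-\partial^jf(y)|}{|x-y|^{\beta-\lfloor\beta\rfloor}},\qquad
	|f|_{\mH^\beta}=\max_{1\le|j|<\beta}\Big\|\frac{|\partial^jf|^\beta}{|f|^{\beta-|j|}}\Big\|_\infty^{1/|j|},\\
	\|f\|_{\mC^\beta}=\|f\|_\infty+\max_{|j|=\lfloor\beta\rfloor}\|\partial^jf\|_\infty+|f|_{\mC^\beta},\qquad
	\|f\|_{\mH^\beta}=\|f\|_{\mC^\beta}+|f|_{\mH^\beta}.
\end{gather*}
Here $0/0$ and an empty maximum are zero. By interpolation, $\|f\|_{\mC^\beta}$ also controls the intermediate derivatives, so $\|fg\|_{\mC^\beta}\le C\|f\|_{\mC^\beta}\|g\|_{\mC^\beta}$.

The sets $\mC^\beta(R)$ and $\mH^\beta(R)$ consist of the probability densities whose respective norm is at most $R$. We always take $R\geq1$. For $d=1$ these are the classes of \cite{RSroots,RSrate,RSsmall}. The flatness seminorm $|\cdot|_{\mH^\beta}$ ensures that every $f\in\mH^\beta(R)$ satisfies
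\begin{align}
	|\partial^jf|\le R^{|j|/\beta}f^{1-|j|/\beta},\qquad 0\le|j|<\beta.
	\label{eq.flat}
\end{align}

Our bounds are expressed through
\[
	\gamma=\frac{2\beta+3d}{2\beta+d},\qquad t_n=R^{\frac d{\beta+d}}n^{-\frac\beta{\beta+d}},\qquad
	I_n(f)=nt_n\int\Big(\frac{t_n}f\Big)^\gamma=R^{\frac{4d}{2\beta+d}}\,n^{\gamma-2}\int f^{-\gamma}.
\]
Up to the power of $R$, $I_n(f)$ is the expression in \eqref{eq.rate}. By Jensen's inequality, $I_n(f)\ge n^{\gamma-2}\ge1/n$. We also need the truncated versions
\[
	\uJ_n(f)=nt_n\int_{\{f\ge t_n\}}\Big(\frac{t_n}f\Big)^\gamma,\qquad
	\oJ_n(f)=nt_n\int\Big(1\wedge\frac{t_n}f\Big)^\gamma.
\]
They satisfy $\uJ_n\le\oJ_n\le I_n$, with equality if $f\ge t_n$. The first part of the next lemma is the multivariate form of Lemma 1 in \cite{RSroots}.

\begin{lem}
\label{lem.flat}
There is $a=a(\beta,d)\in(0,1]$ with the following properties.
\begin{itemize}
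\item[(i)] If $f\in\mH^\beta(R)$ and $|y-x|\le a(f(x)/R)^{1/\beta}$, then $|f(y)-f(x)|\le f(x)/2$.
\item[(ii)] If $f\in\mH^\beta(R_1)$ and $\inf f\le t_n\le1/2$, then $\uJ_n(f)\ge3^{-\gamma}a^d(R/R_1)^{d/\beta}$.
\end{itemize}
In particular, $\uJ_n\ge3^{-\gamma}a^d(1\wedge I_n)$ on $\mH^\beta(R)$ whenever $t_n\le1/2$.
\end{lem}

\begin{proof}
Taylor's formula and \eqref{eq.flat} give $|f(y)-f(x)|\le C(a+a^\beta)f(x)$, which proves (i). For (ii), note that $\sup f\ge1$, so $f(x)=2t_n$ for some $x$. By (i), we have $t_n\le f\le3t_n$ on a set of volume at least $a^d(t_n/R_1)^{d/\beta}$. Now use $nt_n^{1+d/\beta}=R^{d/\beta}$.
\end{proof}

\subsection*{The order of the deficiencies}

A lower bound can only involve densities that may be perturbed inside the parameter space. Fix $R'<R$ and $b>1$. Following \cite{RSrate}, define the band around $f_0$ and the interior of $\Theta$ by
\[
	\mU(f_0)=\{f\in\mH^\beta(R):b^{-1}f_0\le f\le bf_0\},\qquad
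	\Theta^\circ=\{f_0\in\mH^\beta(R'):\mU(f_0)\subset\Theta\}.
\]

\begin{thm}
\label{thm.main}
Let $d\ge1$ and $\beta>0$. There are positive constants $C=C(\beta,d,R)$, $c_0=c_0(\beta,d,b,R'/R)$ and $n_0=n_0(\beta,d,b,R',R)$ such that the following holds for all $\Theta_n\subset\mH^\beta(R)$.
\begin{itemize}
\item[(i)] For $n\ge n_0$,
\[
	c_0\Big(1\wedge\sup_{f\in\Theta_n^\circ}I_n(f)\Big)\le\ud_n(\Theta_n)^2\le\Delta_n(\Theta_n)^2\le C\Big(1\wedge\sup_{f\in\Theta_n}I_n(f)\Big).
\]
\item[(ii)] For $n\ge n_0$,
\[
	\ud_n(\Theta_n)\ge1-2\exp\Big(-c_0\sup_{f\in\Theta_n^\circ}\uJ_n(f)\Big)-\frac1n.
\]
\item[(iii)] If $\beta>d/2$ and $\sup_{f\in\Theta_n}\oJ_n(f)$ is bounded in $n$, then $\limsup_n\Delta_n(\Theta_n)<1$.
\end{itemize}
The same statements hold with $\mE_n^P$ in place of $\mE_n^D$.
\end{thm}

Under \eqref{eq.restr}, part (i) is due to Ray and Schmidt-Hieber \cite{RSrate}. For $d=1$, their lower bound also covers every $\beta>0$, provided that the infimum of the densities is of larger order than $t_n$.

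The first consequence is the multivariate form of Nussbaum's theorem, with the exact rate.

\begin{cor}
\label{cor.nussbaum}
Let $R>2$, $0<\varepsilon<1$ and $\Theta=\{f\in\mC^\beta(R):f\ge\varepsilon\}$. Then
\[
	\ud_n(\Theta)\asymp\Delta_n(\Theta)\asymp1\wedge n^{-\frac{2\beta-d}{4\beta+2d}}.
\]
Hence the experiments are asymptotically equivalent if and only if $\beta>d/2$.
\end{cor}

\begin{proof}
Since $f\ge\varepsilon$, the set $\Theta$ lies in some ball $\mH^\beta(R_1)$, which gives the upper bound. For the lower bound, apply Theorem \ref{thm.main} to $\Theta\cap\mH^\beta(R)$. Its interior contains $f_0\equiv1$ when $R'=2$ and $b=1/\varepsilon$.
\end{proof}

If the lower bound on the densities shrinks with $n$, we obtain the whole transition from zero to one.

\begin{cor}
\label{cor.balls}
Let $R\ge R_0(\beta,d)$, $0\le\varepsilon_n\le1/2$ and $\Theta_n=\{f\in\mH^\beta(R):f\ge\varepsilon_n\}$. Put $v_n=n^{\gamma-2}\varepsilon_n^{-\gamma}\in(0,\infty]$. Then $\ud_n(\Theta_n)^2\asymp\Delta_n(\Theta_n)^2\asymp1\wedge v_n$. Both deficiencies tend to one if $v_n\to\infty$, and for $\beta>d/2$ this condition is also necessary. In particular, $\ud_n(\mH^\beta(R))\to1$ for all $\beta$ and $d$.
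\end{cor}

\begin{proof}
On $\Theta_n$ we have $\oJ_n\le I_n\lesssim v_n$. Let $g$ be the density proportional to $(x_1-1/2)_+^\beta$, and set $R'=\|g\|_{\mH^\beta}+2$, $R_0=2R'$ and $b=2$. With $\varepsilon=2\varepsilon_n\vee t_n$, the density $f_0=\varepsilon+(1-\varepsilon)g$ lies in $\Theta_n^\circ$ for large $n$. It equals $\varepsilon$ on half of the cube, so $\uJ_n(f_0)\gtrsim v_n\wedge nt_n$. As $nt_n\to\infty$, Theorem \ref{thm.main} gives all the claims. For necessity, apply (iii) along a subsequence.
\end{proof}

\subsection*{Asymptotic nonequivalence for small densities}

For $d=1$, the hypothesis of the next result is implied by that of Theorem 1 in \cite{RSsmall}. There it is shown that, for a suitable $c$, one of the two deficiencies is at least $0.007+o(1)$.

\begin{thm}
\label{thm.small}
Let $d\ge1$, $\beta>0$ and $c>1$. Suppose that $f_{0,n}\in\mH^\beta(R)$, that $\inf_xf_{0,n}(x)\le R^{d/(\beta+d)}n^{-\beta/(\beta+d)}$, and that
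\[
	\{f\in\mH^\beta(cR):c^{-1}f_{0,n}\le f\le cf_{0,n}\}\subset\Theta_n.
\]
Then $\liminf_n\ud_n(\Theta_n)>0$. If $c\ge2$, then with $c_1=c_1(\beta,d)>0$,
\[
	\liminf_{n\to\infty}\ud_n(\Theta_n)\ge1-2\exp\big(-c_1c^{d/\beta}\big).
\]
\end{thm}

\begin{proof}
We apply Theorem \ref{thm.main} with radius $cR$ to $\Theta_n\cap\mH^\beta(cR)$. For this radius, Lemma \ref{lem.flat}(ii) gives $\uJ_n(f_{0,n})\ge3^{-\gamma}a^dc^{d/\beta}$ for large $n$. The first claim follows from (i) with $R'=R$ and $b=c$. The second follows from (ii) with $R'=cR/2$ and $b=2$, for which $c_0$ depends only on $\beta$ and $d$.
\end{proof}

The following example shows that, for $\beta>d/2$, Theorem \ref{thm.small} is optimal in two respects. The level $n^{-\beta/(\beta+d)}$ cannot be multiplied by any diverging sequence, and no fixed $c$ gives the limit one.

\begin{cor}
\label{cor.sharp}
Let $\beta>d/2$, $R\ge R_0(\beta,d)$, $b>1$ and $0\le M_n\le n^{\beta/(\beta+d)}$. Let $\Theta_n=\mU(f_{0,n})$, where
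\[
	f_{0,n}(x)\propto(x_1^2+\dots+x_d^2)^{\beta/2}+M_nn^{-\frac\beta{\beta+d}}.
\]
Then $\limsup_n\Delta_n(\Theta_n)<1$ and
\[
	\ud_n(\Theta_n)^2\asymp\Delta_n(\Theta_n)^2\asymp(1+M_n)^{-\frac{(2\beta-d)(\beta+d)}{\beta(2\beta+d)}}.
\]
Thus the experiments are asymptotically equivalent if and only if $M_n\to\infty$.
\end{cor}

\begin{proof}
The function $g(x)=(x_1^2+\dots+x_d^2)^{\beta/2}$ is homogeneous of degree $\beta$ and smooth away from the origin. Hence $\|f_{0,n}\|_{\mH^\beta}$ is bounded by a constant depending only on $\beta$ and $d$. The exponent in the last display equals $d/\beta-\gamma<0$, and so $\int(g+\varepsilon)^{-\gamma}\asymp\varepsilon^{d/\beta-\gamma}$ for $0<\varepsilon\le1$. It follows that $I_n\asymp M_n^{d/\beta-\gamma}$ and $\oJ_n\lesssim1$, uniformly on $\Theta_n$. Now apply Theorem \ref{thm.main}.
\end{proof}

\subsection*{The role of flatness}

For $\beta\le1$ the classes $\mC^\beta(R)$ and $\mH^\beta(R)$ coincide. For $\beta>2$, the upper bound in Theorem \ref{thm.main}(i) is false for $\mC^\beta(R)$, as the next example shows. Its proof is given at the end of the article. We do not determine the distance for small densities that are not flat.

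\begin{prop}
\label{prop.nonflat}
Let $d=1$, $\beta>2$, $\varepsilon=n^{-2/3}$ and $f_j(x)=(12(x-1/2)^2+j\varepsilon)/(1+j\varepsilon)$ for $j=1,2$. These densities are bounded in $\mC^\beta$ and satisfy $n^{\gamma-2}\int f_j^{-\gamma}\to0$, but $\liminf_n\Delta_n(\{f_1,f_2\})>0$.
\end{prop}

\subsection*{Overview of the proof}

We first pass to the Poisson model, as in \cite{lowzhou,nussbaum,RSrate}. A crude comparison is enough. Let $r_n=\sqrt n\log n$. By discarding surplus observations and using Poisson tail bounds, we have for large $n$
\[
	\delta(\mE_n^D,\mE_{n-r_n}^P)\le P\big(\mathrm{Poi}(n-r_n)>n\big)\le\frac1n,\qquad
	\delta(\mE_{n+r_n}^P,\mE_n^D)\le P\big(\mathrm{Poi}(n+r_n)<n\big)\le\frac1n.
\]
The triangle inequality then gives
\begin{align}
\begin{split}
	\delta(\mE_{n+r_n}^P,\mE_n^G)-\tfrac1n&\le\delta(\mE_n^D,\mE_n^G)\le\delta(\mE_{n-r_n}^P,\mE_n^G)+\tfrac1n,\\
	\delta(\mE_n^G,\mE_{n-r_n}^P)-\tfrac1n&\le\delta(\mE_n^G,\mE_n^D)\le\delta(\mE_n^G,\mE_{n+r_n}^P)+\tfrac1n.
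\end{split}
\label{eq.sandwich}
\end{align}
Since $I_n^{1/2}\ge n^{-1/2}$, the terms $1/n$ are negligible in part (i). It therefore suffices to prove Theorem \ref{thm.main}, without the term $1/n$ in (ii), for the pair $\mE_{n'}^P,\mE_n^G$, uniformly over $|n'-n|\le r_n$.

We divide $[0,1]^d$ into cubes with side of order $(f/n)^{1/(2\beta+d)}$. A cube with $\lambda\ge1$ expected observations contributes $1/\lambda$ to the squared distance, and the sum of these contributions is of order $I_n(f)$ when $f\ge t_n$.

The upper bound follows the scheme of \cite{nussbaum}; see also \cite{grama,RSrate}. One half of the data provides a pilot estimator, and the likelihood ratios of the other half are coupled on each cube. For this we use the next theorem. If $N$ is a Poisson process with intensity measure $m$, write $\tN(g)=\int g\,dN-\int g\,dm$. A white noise with intensity $m$ is a centred Gaussian process $(W(g):g\in L^2(m))$ with covariance $\int gg'\,dm$.

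\begin{thm}
\label{thm.coupling}
Let $\beta>d/2$ and let $m$ be a finite measure on $[0,1]^d$. A Poisson process $N$ and a white noise $W$, both with intensity $m$, can be defined on one probability space so that, for all $p\ge2$ and all $g$,
\[
	\big\|\tN(g)-W(g)\big\|_p\le C(p,\beta,d)\,\|g\|_{\mC^\beta}.
\]
\end{thm}

To prove it, we reveal $N$ gradually through Gaussian noise and build $W$ from the innovations. This is Eldan's stochastic localization in its filtering form \cite{elalaoui}; Eldan, Mikulincer and Zhai \cite{emz} used such martingale constructions for central limit theorems. To avoid a logarithmic loss, we average over adding and removing a point, and then apply hypercontractivity. This step adapts an argument of Bonis \cite{bonis} for exchangeable pairs. The bounds in \cite{bonis,emz} concern the norm of the whole error vector and grow with its dimension. We bound each direction separately, in infinite dimension, using that the powers of a Sobolev kernel are dominated by the kernel itself.

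For the lower bound, we use skewed perturbations on disjoint cubes with non-uniform priors, an idea from \cite{RSrate}, which builds on \cite{brownzhang}. We find the priors by comparing Hellinger transforms. This works even when a cube contains a bounded expected number of observations. The cubes are then combined by a monotone version of an inequality of Kontorovich \cite{kontorovich}.

\section{Proofs}

\subsection*{Proof of Theorem \ref{thm.coupling}}

Constants in this proof depend only on $p,\beta,d$. We use four standard facts, for $p\ge2$.
\begin{itemize}
\item Mecke's formula \cite{lastpenrose}: $\E\int F(x,N)\,N(dx)=\int\E F(x,N+\delta_x)\,m(dx)$.
\item The Rosenthal--Kunita inequality \cite{applebaum}: $\|\tN(g)\|_p\le C(\|g\|_{L^2(m)}+\|g\|_{L^p(m)})$.
\item Hypercontractivity \cite{janson}: $\|U\|_p\le(p-1)^{q/2}\|U\|_2$ for $U$ in the $q$th Wiener chaos.
\item Burkholder's inequality, in the form $\|\sum_kd_k\|_p^2\le C\sum_k\|d_k\|_p^2$ for martingale differences $d_k$.
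\end{itemize}

{\it A Sobolev space.} Put $\alpha=(\beta+d/2)/2$ and $w_k=(1+|k|)^{-2\alpha}$ for $k\in\mathbb Z^d$. Let $\HH$ be the Hilbert space of real functions $g=\sum_k\hat g_ke^{ik\cdot x}$ with $\|g\|^2=\sum_k|\hat g_k|^2/w_k<\infty$. As $\alpha<\beta$, every $\mC^\beta$-function on $[0,1]^d$ has a $2\pi$-periodic extension with $\|g\|\le C\|g\|_{\mC^\beta}$. It is therefore enough to bound the coupling error by $C\|g\|$.

Since $\alpha>d/2$, the weights are summable and $\HH$ has the bounded reproducing kernel $K_x(y)=K(x,y)=\sum_kw_ke^{ik\cdot(x-y)}$. In particular, $\|g\|_\infty\le C\|g\|$. Define $\Sigma g=\int g(x)K_x\,m(dx)$. This is a positive trace class operator on $\HH$ with $\langle\Sigma g,g'\rangle=\int gg'\,dm$. Hence
\begin{align}
	\|g\|_{L^2(m)}+\|g\|_{L^p(m)}\le2\|g\|_{L^2(m)}+\|g\|_\infty\le C\big(\|\Sigma^{1/2}g\|+\|g\|\big).
	\label{eq.Lp}
\end{align}
One of $|l|$ and $|k-l|$ is at least $|k|/2$, so $w*w\le Aw$ with $A=2^{2\alpha+1}\sum_kw_k\geq 1$. The Fourier coefficients of $K^q$ are the $q$-fold convolution $w^{*q}\le A^qw$. For all $q\ge1$, it follows that
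\begin{align}
	\iint g(x)g(y)K(x,y)^q\,m(dx)m(dy)=\sum_kw_k^{*q}\Big|\int g(x)e^{ik\cdot x}m(dx)\Big|^2\le A^q\|\Sigma g\|^2.
	\label{eq.powers}
\end{align}

{\it Construction of $W$.} Let $(e_i)$ be an orthonormal basis of $\HH$ with $\Sigma e_i=\sigma_ie_i$, and write $g_i=\langle g,e_i\rangle$. Take standard Brownian motions $B^i$ and standard normal variables $\zeta_i$, independent of each other and of $N$. Put
\[
	B_s(g)=\sum_ig_iB_s^i,\qquad X_i=\tN(e_i),\qquad Z_s^i=sX_i+B_s^i,\qquad0\le s\le1.
\]
Let $\mF_s$ be generated by $(Z_r^i:r\le s,\,i\ge1)$, and let $\widehat X_s^i$ be a progressively measurable version of $\E[X_i|\mF_s]$. The innovations
\[
	\bar B_s^i=Z_s^i-\int_0^s\widehat X_r^i\,dr=B_s^i+\int_0^s(X_i-\widehat X_r^i)\,dr
\]
are continuous $(\mF_s)$-martingales with the same covariations as the $B^i$. By L\'evy's theorem, they are independent standard Brownian motions. Set
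\[
	\Gamma_i(s)=\frac{\sigma_i}{1+s\sigma_i},\qquad W(e_i)=\int_0^1\Gamma_i(s)\,d\bar B_s^i+\Gamma_i(1)^{1/2}\zeta_i.
\]
Since $\Gamma_i'=-\Gamma_i^2$, the $W(e_i)$ are independent with law $N(0,\sigma_i)$. In $L^2(m)$, the $e_i$ are orthogonal with squared norms $\sigma_i$, and their span is dense because $\HH$ contains the trigonometric polynomials. So $W$ extends by linearity and isometry to a white noise with intensity $m$.

By continuity, we may assume that $g$ is a finite linear combination of the $e_i$. Define the martingale
\[
	D_s(g)=\E\big[\tN(g)-B_1(\Sigma g)\,\big|\,\mF_s\big]=\E\big[\tN(g)-B_s(\Sigma g)\,\big|\,\mF_s\big].
\]
We have $X_i-\Gamma_i(s)Z_s^i=(X_i-\sigma_iB_s^i)/(1+s\sigma_i)$, and integration by parts gives
\[
	\Gamma_i(1)Z_1^i=\int_0^1\Gamma_i(s)\,d\bar B_s^i+\int_0^1\Gamma_i(s)\big(\widehat X_s^i-\Gamma_i(s)Z_s^i\big)\,ds.
\]
Combining these two identities yields
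\begin{align}
\begin{split}
	\tN(g)-W(g)={}&\tN\big((1+\Sigma)^{-1}g\big)-B_1\big(\Sigma(1+\Sigma)^{-1}g\big)-\sum_ig_i\Gamma_i(1)^{1/2}\zeta_i\\
	&+\int_0^1D_s\big(\Sigma(1+s\Sigma)^{-2}g\big)\,ds.
\end{split}
\label{eq.error}
\end{align}
The first term has $L^p$-norm at most $C\|g\|$, by the Rosenthal--Kunita inequality and \eqref{eq.Lp}. The next two are centred Gaussian variables with variance at most $\|g\|^2$. It remains to bound the integral.

{\it A bound for $D_s$.} We claim that, for $0<s\le1$,
\begin{align}
	\|D_s(g)\|_p^2\le C\big(s\|\Sigma^{1/2}g\|^2+s\|g\|^2+s^3\|\Sigma g\|^2\big).
	\label{eq.Dbound}
\end{align}
Let $\Phi$ be a bounded measurable function of $(Z_r)_{r\le s}$, and let $\Phi_x^\pm$ be its value at the shifted path $(Z_r^i\pm re_i(x))_{r\le s,\,i\ge1}$. Adding a point $x$ to $N$ turns $\Phi$ into $\Phi_x^+$, and $\Phi_x^-$ into $\Phi$. Two applications of Mecke's formula therefore give
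\[
	\E[\Phi\tN(g)]=\E\int g(x)(\Phi_x^+-\Phi)\,m(dx)=\E\int g(x)(\Phi-\Phi_x^-)\,N(dx).
\]
The coordinates of $K_x$ are $e_i(x)$. By the Cameron--Martin formula,
\[
	\E[\Phi_x^\pm|N]=\E[\Phi T_x^\pm|N],\qquad T_x^\pm=\exp\big(\pm B_s(K_x)-sK(x,x)/2\big).
\]
Insert this in the two expressions for $\E[\Phi\tN(g)]$ and take their average. Since $\Phi$ is arbitrary and $B_s(\Sigma g)=\int g(x)B_s(K_x)\,m(dx)$, we obtain $D_s(g)=\E[U+V|\mF_s]$, where
\[
	U=\int g(x)\Big(\frac{T_x^+-T_x^-}2-B_s(K_x)\Big)m(dx),\qquad V=\frac12\int g(x)(1-T_x^-)\,(N-m)(dx).
\]
The chaos expansion of $T_x^\pm$ is $\sum_{q\ge0}(\pm1)^qH_q(x)$, with $H_0=1$, $H_1(x)=B_s(K_x)$ and $\E H_q(x)H_q(y)=s^qK(x,y)^q/q!$. Only odd orders $q\ge3$ appear in $U$. By hypercontractivity and \eqref{eq.powers},
\[
	\|U\|_p\le\sum_{q\ge3}\frac{((p-1)As)^{q/2}}{\sqrt{q!}}\|\Sigma g\|\le Cs^{3/2}\|\Sigma g\|.
\]
The same expansion gives $\|1-T_x^-\|_p\le Cs^{1/2}$. Apply the Rosenthal--Kunita inequality to $V$ conditionally on the Brownian motions, and then Minkowski's integral inequality. This gives $\|V\|_p\le Cs^{1/2}(\|g\|_{L^2(m)}+\|g\|_{L^p(m)})$. Now \eqref{eq.Dbound} follows from \eqref{eq.Lp} and Jensen's inequality.

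{\it The integral in \eqref{eq.error}.} With $s_j=2^{-j}u$, this integral equals $\int_{1/2}^1S(u)\,du/u$, where
\[
	S(u)=\sum_{j\ge0}D_{s_j}\big(s_j\Sigma(1+s_j\Sigma)^{-2}g\big)=\sum_{k\ge0}(D_{s_k}-D_{s_{k+1}})(g^{(k)})
\]
and $g^{(k)}=\sum_{j\le k}s_j\Sigma(1+s_j\Sigma)^{-2}g$. The rearranged double series converges absolutely in $L^p$ by \eqref{eq.Dbound}. For every $\sigma\ge0$,
\begin{align}
	\sum_{j\le k}\frac{s_j\sigma}{(1+s_j\sigma)^2}\le2\int_{s_k/2}^\infty\frac{\sigma\,ds}{(1+s\sigma)^2}\le\frac4{1+s_k\sigma}.
	\label{eq.dyadic}
\end{align}
Thus $|g_i^{(k)}|\le4|g_i|/(1+s_k\sigma_i)$. The last expression for $S(u)$ is a sum of martingale differences, so Burkholder's inequality and \eqref{eq.Dbound} give
\[
	\|S(u)\|_p^2\le C\sum_ig_i^2\sum_{k\ge0}\frac{s_k\sigma_i+s_k+s_k^3\sigma_i^2}{(1+s_k\sigma_i)^2}\le C\|g\|^2.
\]
In the last step, the first term in the numerator is handled by \eqref{eq.dyadic}, and each of the others contributes at most $\sum_ks_k\le2$. This proves Theorem \ref{thm.coupling}.\qed

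\subsection*{Upper bounds in Theorem \ref{thm.main}}

If $\beta\le d/2$, then $I_n\ge1$ and there is nothing to prove. Let $\beta>d/2$. We first turn Theorem \ref{thm.coupling} into a comparison of likelihood ratios.

\begin{lem}
\label{lem.local}
Let $\tau\ge1$, $m([0,1]^d)\le\tau$ and $|\mu-1|\le\tau^{-1/2}$, and take $(N,W)$ from Theorem \ref{thm.coupling}. For $\|\theta\|_{\mC^\beta}\le1$, put $\eta=2(e^{\theta/2}-1)$ and
\[
	L_1=\exp\Big(\tN(\theta)-\int(e^\theta-1-\theta)\,dm\Big),\qquad L_2=\exp\Big(\sqrt\mu\,W(\eta)-\frac\mu2\int\eta^2\,dm\Big).
\]
Then, for every $\kappa>0$,
\[
	\E\big[(1+L_1+L_2)\log^2(L_1/L_2)\big]\le C(\kappa,\beta,d)\,\tau^{-1}\exp\big(\kappa\tau\|\theta\|_{\mC^\beta}^2\big).
\]
\end{lem}

\begin{proof}
Put $u=\sqrt\tau\|\theta\|_{\mC^\beta}$ and write
\[
	\log\frac{L_1}{L_2}=\big(\tN(\theta)-W(\theta)\big)+W(\theta-\sqrt\mu\,\eta)+\frac{\mu-1}2\int\eta^2\,dm+\int(e^\theta-4e^{\theta/2}+3+\theta)\,dm.
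\]
Here $|\theta-\eta|\le C\theta^2$, and the last integrand is bounded by $C|\theta|^3$. With Theorem \ref{thm.coupling}, this gives $\|\log(L_1/L_2)\|_p\le C_p\tau^{-1/2}(1+u)^3$ for all $p\ge2$. For $1<q\le2$,
\[
	\log\E L_1^q=\int\big(e^{q\theta}-1-q(e^\theta-1)\big)dm,\qquad\log\E L_2^q=\frac{q(q-1)\mu}2\int\eta^2\,dm.
\]
Both are at most $C(q-1)u^2$, with an absolute constant $C$. Choose $q$ so that $C(q-1)\le\kappa/2$, and apply H\"older's inequality with $p=2q/(q-1)$. The factor $(1+u)^6$ is at most a constant times $e^{\kappa u^2/2}$.
\end{proof}

Let $\mathbb P$ be the law of $(N,W)$. Since $e^{-y}-1+y\le\frac12y^2(1+e^{-y})$ and $\E L_1=\E L_2=1$,
\begin{align}
	\KL(L_1\mathbb P,L_2\mathbb P)\vee\KL(L_2\mathbb P,L_1\mathbb P)\le\tfrac12\E\big[(L_1+L_2)\log^2(L_1/L_2)\big].
	\label{eq.KL}
\end{align}

The next result transforms one sample with the help of an independent pilot sample. Let $n_1,n_2,n_3\in[n/4,n]$ with $|n_2-n_3|\le r_n$. The pilot experiment $(\Pi_f)$ is either $\mE_{n_1}^P$ or $\mE_{n_1}^G$. The input and target experiments $(P_f)$ and $(P_f')$ are $\mE_{n_2}^P$ and $\mE_{n_3}^G$, in either order.

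\begin{prop}
\label{prop.step}
There are $C,M_0,n_0$, depending only on $\beta,d,R$, such that the following holds for $n\ge n_0$ and $M_0\le M\le n^2$. There are Markov kernels $\sM_\omega$, depending measurably on the pilot observation $\omega$, and for each $f\in\mH^\beta(R)$ an event $\Omega_f$, with
\[
	\Pi_f(\Omega_f^c)\le\frac{C\oJ_n(f)}M,\qquad\int_{\Omega_f}\KL(\sM_\omega P_f,P_f')\,\Pi_f(d\omega)\le CM^2\oJ_n(f).
\]
\end{prop}

\begin{proof}
{\it Cubes.} For a dyadic cube $Q\subset[0,1]^d$ with lower corner $y_Q$ and side $h_Q$, put
\[
	\ell_Q=nh_Q^{2\beta+d},\qquad\tau_Q=nh_Q^d\ell_Q,\qquad\text{so that}\quad h_Q^\beta=\ell_Q\tau_Q^{-1/2}.
\]
We aim to select cubes on which $f\asymp\ell_Q$. With $A_0=2^{2\beta+d+2}$, let
\[
	\mD=\{Q:\tau_Q\ge M\},\qquad\mD_f=\{Q\in\mD:\sup\nolimits_Qf\le A_0\ell_Q\}.
\]
Every $Q\in\mD_f$ containing $x$ satisfies $\ell_Q\ge f(x)/A_0$ and $\ell_Q\ge n^{-\beta/(\beta+d)}$. Also $\tau_Q^{-1}=n^{\gamma-2}\int_Q\ell_Q^{-\gamma}dx$. Summing a geometric series at each $x$ gives
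\begin{align}
	\sum_{Q\in\mD_f}\tau_Q^{-1}\le Cn^{\gamma-2}\int(f\vee t_n)^{-\gamma}\le C\oJ_n(f).
	\label{eq.sum}
\end{align}
For $M_0$ large, all $Q\in\mD$ satisfy $h_Q\le a(\ell_Q/(2R))^{1/\beta}$. Applying Lemma \ref{lem.flat}(i) at a maximum point of $f$ on the closure of $Q$, we get
\begin{align}
	\sup\nolimits_Qf\ge\ell_Q/2\quad\Longrightarrow\quad\sup\nolimits_Qf\le2\inf\nolimits_Qf.
	\label{eq.compare}
\end{align}

{\it Pilot estimators.} Let $\rho=1$ for a Poisson pilot and $\rho=1/2$ for a Gaussian pilot. Let $\varphi_1\equiv1,\varphi_2,\dots$ be an orthonormal basis, in $L^2([0,1]^d)$, of the polynomials of degree at most $\lfloor\beta\rfloor$. Define
\[
	F_Q(z)=\big(f(y_Q+h_Qz)/\ell_Q\big)^\rho,\qquad\xi_{Q,i}=\int_{[0,1]^d}F_Q\varphi_i.
\]
According to the type of the pilot, an unbiased estimator $\widehat\xi_{Q,i}$ of $\xi_{Q,i}$ is
\[
	\frac1{n_1h_Q^d\ell_Q}\int_Q\varphi_i\Big(\frac{x-y_Q}{h_Q}\Big)N(dx)\qquad\text{or}\qquad\frac1{2h_Q^d\sqrt{\ell_Q}}\int_Q\varphi_i\Big(\frac{x-y_Q}{h_Q}\Big)dY(x).
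\]
For $Q\in\mD_f$, its variance is at most $C/\tau_Q$, and each Poisson point contributes at most $C/\tau_Q$ in absolute value. Put $E_Q=\max_i|\widehat\xi_{Q,i}-\xi_{Q,i}|$. By Bernstein's inequality or the Gaussian tail bound, there is $c_2>0$ with
\begin{align}
	\Pi_f(E_Q>u)\le C\exp(-c_2\tau_Qu^2),\qquad0\le u\le1,\quad Q\in\mD_f.
	\label{eq.tail}
\end{align}
For a constant $\varepsilon_0\le1/4$ to be fixed below, let $\Omega_f=\{E_Q\le\varepsilon_0\text{ for all }Q\in\mD_f\}$. By \eqref{eq.tail} and \eqref{eq.sum}, $\Pi_f(\Omega_f^c)\le C\sum_{Q\in\mD_f}\tau_Q^{-2}\le C\oJ_n(f)/M$.

{\it The partition.} Begin by examining $[0,1]^d$. An examined cube $Q$ is \emph{selected} if $\widehat\xi_{Q,1}\ge1$. Otherwise its children are examined if they belong to $\mD$, and $Q$ is \emph{discarded} if they do not. The selected and discarded cubes partition $[0,1]^d$.

Work on $\Omega_f$, and let $Q\in\mD_f$ be examined. If $Q$ is not selected, then $\inf F_Q\le5/4$. Hence $\inf_Qf\le2\ell_Q$, and $\sup_Qf\le4\ell_Q$ by \eqref{eq.compare}. The choice of $A_0$ then ensures that the examined children of $Q$ lie in $\mD_f$. If $Q$ is selected, then $\sup F_Q\ge3/4$, so $\sup_Qf\ge\ell_Q/2$ and $\inf_Qf\ge\ell_Q/4$. The unit cube lies in $\mD_f$ for $n\ge R$. By induction, so do all examined cubes, and
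\begin{align}
\begin{aligned}
	&\ell_Q/4\le f\le A_0\ell_Q&&\text{on selected cubes},\\
	&f\le4\ell_Q\ \text{ and }\ \tau_Q\le4^{\beta+d}M&&\text{on discarded cubes}.
\end{aligned}
\label{eq.types}
\end{align}

{\it The kernel.} For a selected cube, round each $\widehat\xi_{Q,i}$ to the nearest multiple of $\tau_Q^{-1/2}$. Let $\widehat F_Q$ be the polynomial with these coefficients. If it is positive on $[0,1]^d$, define $f_*$ on $Q$ by $f_*(y_Q+h_Qz)=\ell_Q\widehat F_Q(z)^{1/\rho}$. Identify $Q$ with $[0,1]^d$, and let $m$ be the image of the measure $n_2f_*(x)dx$. Represent Gaussian data $Y$ on $Q$ by
\[
	W(g)=\sqrt{n_2n_3}\int_Qg\sqrt{f_*}\,\big(dY-2\sqrt{f_*}\,dx\big).
\]
This transformation is invertible, and under $f_*$ it gives a white noise with intensity $m$. The kernel on $Q$ is the conditional law of $W$ given $N$, or of $N$ given $W$, in the coupling of Theorem \ref{thm.coupling}.

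On all other cubes of the partition, the kernel returns no points if the target is Poisson, and pure noise if the target is Gaussian. The kernel $\sM_\omega$ acts independently on the different cubes. Only countably many kernels occur, so the dependence on $\omega$ is measurable.

{\it The error on a selected cube.} Work again on $\Omega_f$. The function $G(z)=f(y_Q+\ell_Q^{1/\beta}z)/\ell_Q$ is defined on a cube of side $\tau_Q^{-1/(2\beta)}\le1$ and takes values in $[1/4,A_0]$. By \eqref{eq.flat}, its derivatives of order less than $\beta$ are bounded by a constant, and its H\"older seminorm is at most $R$. The chain and product rules give such bounds for $G^{\rho}$ and $G^{-\rho}$ too. Since $F_Q(z)=G^\rho(\tau_Q^{-1/(2\beta)}z)$,
\[
	\|1/F_Q\|_{\mC^\beta}\le C,\qquad|F_Q|_{\mC^\beta}\le C\tau_Q^{-1/2}.
\]
The projection onto the span of the $\varphi_i$ is bounded on $\mC^\beta$ and reproduces the Taylor polynomial of $F_Q$. Hence $\|F_Q-\sum_i\xi_{Q,i}\varphi_i\|_{\mC^\beta}\le C|F_Q|_{\mC^\beta}$, and therefore $\|\widehat F_Q/F_Q-1\|_{\mC^\beta}\le C(\tau_Q^{-1/2}+E_Q)$. Take $\varepsilon_0$ small and $M_0$ large. Then $\widehat F_Q>0$, and the power series of the logarithm shows that $\theta=\rho^{-1}\log(F_Q/\widehat F_Q)$ satisfies
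\[
	\|\theta\|_{\mC^\beta}\le C(\tau_Q^{-1/2}+E_Q)\le1.
\]
Since $f=f_*e^\theta$ on $Q$, the mass of $m$ is at most $\tau=eA_0\tau_Q$. By \eqref{eq.types}, $\ell_Q\le4R$, so $\tau\le Cn^{2\beta/(2\beta+d)}$. Thus $\mu=n_3/n_2$ satisfies $|\mu-1|\le4r_n/n\le\tau^{-1/2}$ for $n\ge n_0$, and Lemma \ref{lem.local} applies.

The variables $L_1$ and $L_2$ of that lemma are the likelihood ratios of $f$ against $f_*$ for the Poisson and the Gaussian data on $Q$. If the input is Poisson, the joint law of input and output under $f$ is $L_1\mathbb P$, while the target law is the $W$-marginal of $L_2\mathbb P$. If the input is Gaussian, the roles are exchanged. Passing to marginals cannot increase the divergence. By \eqref{eq.KL} and Lemma \ref{lem.local} with $\kappa$ small, the divergence on $Q$ is at most
\[
	C\tau_Q^{-1}\exp(c_2\tau_QE_Q^2/2).
\]
By \eqref{eq.tail}, the integral of this bound over $\Omega_f$ is at most $C\tau_Q^{-1}$.

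{\it Conclusion.} On a discarded cube, the divergence is $n_2\int_Qf$ for a Poisson target and $2n_3\int_Qf$ for a Gaussian target. By \eqref{eq.types}, on $\Omega_f$ both are at most $8\tau_Q\le CM^2\tau_Q^{-1}$. Given $\omega$, the laws $\sM_\omega P_f$ and $P_f'$ are products over the partition, so the divergences add. Summing over all $Q\in\mD_f$ and using \eqref{eq.sum} completes the proof.
\end{proof}

{\it Proof of the upper bound in (i).} Keep the pilot observation $\omega$ and apply $\sM_\omega$ to the input. This defines a kernel $\sM$ on the product experiment. For $M=M_0$, Pinsker's and Jensen's inequalities give
\begin{align}
	\big\|\sM(\Pi_f\otimes P_f)-\Pi_f\otimes P_f'\big\|_{\TV}\le C\big(\oJ_n(f)+\oJ_n(f)^{1/2}\big).
	\label{eq.step}
\end{align}
Consider the three experiments
\begin{align}
	\mE_{n'/2}^P\otimes\mE_{n'/2}^P,\qquad\mE_{n'/2}^P\otimes\mE_{n/2}^G,\qquad\mE_{n/2}^G\otimes\mE_{n/2}^G.
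	\label{eq.chain}
\end{align}
By sufficiency, the first is equivalent to $\mE_{n'}^P$ and the last to $\mE_n^G$. Neighbouring experiments share a factor, which serves as the pilot. So \eqref{eq.step} applies to both steps, in both directions. As deficiencies are at most one and $\oJ_n\le I_n$, the upper bound follows.

{\it Proof of (iii).} For probability measures $P\ll P'$, we have $\int\log_+(dP/dP')\,dP\le\KL(P,P')+1$. Hence, for every measurable $0\le\phi\le1$ and $T>0$,
\[
	P\phi\le e^TP'\phi+(\KL(P,P')+1)/T.
\]
Applying this for each $\omega\in\Omega_f$, we obtain from Proposition \ref{prop.step}
\[
	\sM(\Pi_f\otimes P_f)\phi\le e^T(\Pi_f\otimes P_f')\phi+\frac{C\oJ_n(f)}M+\frac{CM^2\oJ_n(f)+1}T.
\]
Since $\oJ_n$ is bounded, the sum of the last two terms can be made arbitrarily small by choosing first $M$ and then $T$, independently of $n$ and $f$.

Go through \eqref{eq.chain} in either direction. In the first step, make this sum at most $1/4$, with $T=T_1$. In the second, make it at most $e^{-T_1}/4$, with $T=T_2$. Put $C_1=e^{T_1+T_2}$. An event of probability $v$ under the final target law then has probability at most $1/2+C_1v$ under the output of the composed kernel. The difference is at most
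\[
	\min\{1-v,\ 1/2+(C_1-1)v\}\le1-1/(2C_1).
\]
Together with \eqref{eq.sandwich}, this proves (iii).\qed

\subsection*{Lower bounds in Theorem \ref{thm.main}}

Fix $f_0\in\Theta_n^\circ$. In this proof, the positive constants $c$ and $C$ depend only on $\beta,d,b$ and $R'/R$. Only the meaning of ``large $n$'' depends on $R$ itself.

{\it Construction of the alternatives.} Put
\[
	h(x)=\Big(\frac{f_0(x)}{nR^2}\Big)^{\frac1{2\beta+d}},\qquad\lambda(x)=nf_0(x)h(x)^d=\Big(\frac{f_0(x)}{t_n}\Big)^{\frac{\gamma+1}2}.
\]
If $f_0(x)\ge t_n$, then $\lambda(x)\ge1$ and $Rh(x)^\beta=f_0(x)\lambda(x)^{-1/2}$, so $h(x)\le(f_0(x)/R)^{1/\beta}\le1$. For each such $x$, take the dyadic cube containing $x$ with side in $(ah(x)/2,ah(x)]$. Let $Q_1,\dots,Q_k$ be the maximal cubes in this finite family. Write $x_i$ for a point that gave rise to $Q_i$, and $\lambda_i=\lambda(x_i)$.

The cubes are disjoint and cover $\{f_0\ge t_n\}$. By Lemma \ref{lem.flat}(i), $1/2\le f_0/f_0(x_i)\le3/2$ on $Q_i$. Therefore
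\begin{align}
	\uJ_n(f_0)=\int_{\{f_0\ge t_n\}}\frac{nf_0}{\lambda^2}\le C\sum_{i=1}^k\frac1{\lambda_i}.
	\label{eq.cover}
\end{align}
Also $\lambda_i\le(R/t_n)^{(\gamma+1)/2}=(nR)^{2\beta/(2\beta+d)}$, so that $r_n/n=o(\lambda_i^{-1/2})$, uniformly in $i$ and $f_0$.

Fix a smooth $\psi$ with compact support in $(0,1)^d$ such that $\int\psi=0$, $\|\psi\|_\infty\le1$ and $\int\psi_+^3>9\int\psi_-^3$. A narrow positive bump together with a wide negative one will do. For a small constant $\nu\le1/16$, define
\[
	\psi_i(x)=\nu\lambda_i^{-1/2}f_0(x_i)\,\psi\Big(\frac{x-y_{Q_i}}{h_{Q_i}}\Big),\qquad f_\omega=f_0+\sum_{i=1}^k\omega_i\psi_i,\qquad\omega\in\{0,1\}^k.
\]
The factor in front of $\psi$ equals $\nu Rh(x_i)^\beta$, and the supports are disjoint. Hence, with $C$ independent of $\nu$,
\[
	|f_\omega-f_0|_{\mC^\beta}\le C\nu R,\qquad|\partial^j(f_\omega-f_0)|\le C\nu R^{|j|/\beta}f_0^{1-|j|/\beta},\quad0\le|j|<\beta.
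\]
This gives $\|f_\omega\|_{\mC^\beta}\le\|f_0\|_{\mC^\beta}+C\nu R$. Since $|f_\omega-f_0|\le2\nu f_0$, it also gives
\[
	|f_\omega|_{\mH^\beta}\le\max_{1\le l<\beta}\bigg(\frac{|f_0|_{\mH^\beta}^{l/\beta}+C\nu R^{l/\beta}}{1-2\nu}\bigg)^{\beta/l}\le|f_0|_{\mH^\beta}+C'\nu R.
\]
For small $\nu$, all $f_\omega$ are therefore densities in $\mU(f_0)\subset\Theta_n$.

{\it Bayes risks on one cube.} Fix $i$ and put $u=\psi_i/f_0$ on $Q_i$, so that $|u|\le2\nu\lambda_i^{-1/2}$. Let $L_1$ and $L_2$ be the likelihood ratios of $f_0+\psi_i$ against $f_0$ in $\mE_{n'}^P$ and $\mE_n^G$. Under $f_0$, their Hellinger transforms are given, for $0<s<1$, by
\begin{align*}
	\log\E L_1^s&=-n'\int_{Q_i}f_0\big(1+su-(1+u)^s\big),\\
	\log\E L_2^s&=-2s(1-s)\,n\int_{Q_i}f_0\big(\sqrt{1+u}-1\big)^2.
\end{align*}
Both expressions are bounded by a constant. Expanding in $u$ gives
\[
	\log\E L_1^s-\log\E L_2^s=\frac{s(1-s)(1-2s)}{12}\,n\int_{Q_i}f_0u^3+O\Big(\frac{\nu^4}{\lambda_i}+\frac{r_n}n\Big).
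\]
The choice of $\psi$ ensures that
\[
	n\int_{Q_i}f_0u^3\ge\nu^3\lambda_i^{-1/2}\Big(\frac a2\Big)^d\Big(\frac49\int\psi_+^3-4\int\psi_-^3\Big),
\]
where the last factor is positive. Now fix $\nu$ sufficiently small. For large $n$, we obtain
\begin{align}
	\E L_1^{1/4}-\E L_2^{1/4}\ge c\lambda_i^{-1/2},\qquad\E L_1^{3/4}-\E L_2^{3/4}\le-c\lambda_i^{-1/2}.
	\label{eq.skew}
\end{align}
Put $\Psi(z)=\E(z\wedge L_1)-\E(z\wedge L_2)$. The identity $y^s=s(1-s)\int_0^\infty(z\wedge y)z^{s-2}dz$ shows that
\begin{align}
	\E L_1^s-\E L_2^s=s(1-s)\int_0^\infty\Psi(z)z^{s-2}\,dz.
	\label{eq.mellin}
\end{align}

To control the tails of this integral, we use Lemma \ref{lem.local} with $d=\beta=1$. Let $\varepsilon=4\nu\lambda_i^{-1/2}$, and let $m$ be the image of the measure $n'f_0\,dx$ on $Q_i$ under the map $\frac12(1+\varepsilon^{-1}\log(1+u))$, which takes values in $[0,1]$. Take $\theta(y)=\varepsilon(2y-1)$, $\tau=3\lambda_i$ and $\mu=n/n'$. The two variables in Lemma \ref{lem.local} then have the same marginal laws as the present $L_1$ and $L_2$, and $\tau\|\theta\|_{\mC^1}^2\le C$. Since
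\[
	|z\wedge L_1-z\wedge L_2|\le\big(z\wedge(L_1+L_2)\big)\,|\log(L_1/L_2)|,
\]
the lemma and the Cauchy--Schwarz inequality give $|\Psi(z)|\le C\lambda_i^{-1/2}(z\wedge1)$.

For $s\in\{1/4,3/4\}$, the range $z\notin[1/z_0,z_0]$ therefore contributes at most $Cz_0^{-1/4}\lambda_i^{-1/2}$ to \eqref{eq.mellin}. Let $z_0$ be a large constant. By \eqref{eq.skew}, there are $z_i^+,z_i^-\in[1/z_0,z_0]$ with $\pm\Psi(z_i^\pm)\ge c\lambda_i^{-1/2}$.

If the prior gives $\omega_i=0$ the probability $z/(1+z)$, the smallest probability of misclassifying $\omega_i$ is $\E(z\wedge L_j)/(1+z)$. For $z=z_i^+$, the Poisson error probability thus exceeds the Gaussian one by at least $c\lambda_i^{-1/2}$. For $z=z_i^-$, the reverse holds.

{\it Combining the cubes.} We need the following lemma. Kontorovich \cite{kontorovich} proved a lower bound of order $1\wedge\sigma$ for the total variation distance between product measures. Here the test must also be monotone.

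\begin{lem}
\label{lem.bernoulli}
Let $0\le q_i<q_i+\varepsilon_i\le p_i\le1$ and $\sigma^2=\sum_{i=1}^k\varepsilon_i^2$. Write $\E_p$ and $\E_q$ for the expectations under the corresponding product Bernoulli laws. There is a coordinatewise nondecreasing $\phi:\{0,1\}^k\to[0,1]$ with
\[
	\E_p\phi-\E_q\phi\ge\max\big\{(1\wedge\sigma)/8,\ 1-2e^{-\sigma^2/2}\big\}.
\]
\end{lem}

\begin{proof}
Let $S(\chi)=\sum_i\varepsilon_i(\chi_i-q_i)/\sigma$. The second bound follows from Hoeffding's inequality with $\phi=1\{S>\sigma/2\}$.

For the first, we may reduce the $\varepsilon_i$ and $p_i$ so that $\sigma$ becomes $1\wedge\sigma$ and $p_i=q_i+\varepsilon_i$. Let $\phi$ be $(S+3)/6$, truncated to $[0,1]$. Change the parameters from $q_i$ to $p_i$ one at a time. At step $i$, the sum $S$ without its $i$th term has mean in $[0,1]$ and variance at most $1/4$. It thus lies in $[-2,2]$ with probability at least $3/4$. On this event, switching $\chi_i$ from $0$ to $1$ raises $\phi$ by $\varepsilon_i/(6\sigma)$. So step $i$ raises the expectation by at least $\varepsilon_i^2/(8\sigma)$, and we sum over $i$.
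\end{proof}

Let $\mE,\mE'$ be the experiments $\mE_{n'}^P,\mE_n^G$, in either order. By the previous step, we can give the $\omega_i$ independent priors such that the Bayes error probabilities $p_i$ in $\mE$ and $q_i$ in $\mE'$ satisfy $p_i-q_i\ge\varepsilon_i:=c\lambda_i^{-1/2}$. With $\phi$ from Lemma \ref{lem.bernoulli}, estimate $\omega$ under the loss
\[
	\phi\big(1\{\widehat\omega_1\ne\omega_1\},\dots,1\{\widehat\omega_k\ne\omega_k\}\big).
\]
In both experiments the likelihood factorizes over the cubes, so the $\omega_i$ are independent under the posterior. Given the data and the decision, the error indicators are therefore independent. The coordinatewise Bayes rule minimizes all their conditional means at once. As $\phi$ is nondecreasing, this rule is optimal.

Its error indicators are also unconditionally independent, so the two Bayes risks are $\E_p\phi$ and $\E_q\phi$. Hence $\delta(\mE,\mE')\ge\E_p\phi-\E_q\phi$. By \eqref{eq.cover}, $\sigma^2\ge c\uJ_n(f_0)$, and so
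\[
	\delta(\mE,\mE')\ge\max\Big\{c\big(1\wedge\uJ_n(f_0)\big)^{1/2},\ 1-2\exp\big(-c\uJ_n(f_0)\big)\Big\}.
\]
Take the supremum over $f_0\in\Theta_n^\circ$. With Lemma \ref{lem.flat} and \eqref{eq.sandwich}, this gives (ii) and the lower bound in (i). The proof of Theorem \ref{thm.main} is complete.\qed

\begin{proof}[Proof of Proposition \ref{prop.nonflat}]
The $f_j$ are quadratic polynomials with bounded coefficients. Moreover, $n^{\gamma-2}\int f_j^{-\gamma}\asymp n^{\gamma-2}\varepsilon^{1/2-\gamma}=n^{(5\gamma-7)/3}$, and $\gamma<7/5$ for $\beta>2$.

Let $L_1$ and $L_2$ be the likelihood ratios of $f_2$ against $f_1$ in $\mE_n^D$ and $\mE_n^G$, and define $\Psi$ as above. Comparing Bayes risks gives $|\Psi(z)|\le\min\{z,1,(1+z)\Delta_n\}$. Suppose that $\Delta_n\to0$ along a subsequence. By \eqref{eq.mellin} and dominated convergence, $\E L_1^s-\E L_2^s\to0$ for $0<s<1$. Since $\E L_2^{1/4}=\E L_2^{3/4}$, it follows that $\E L_1^{1/4}-\E L_1^{3/4}\to0$ along this subsequence.

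On the other hand, put $u=f_2/f_1-1$ and $k_s(u)=1+su-(1+u)^s$. Then $\E L_1^s=(1-\int f_1k_s(u))^n$. Under the substitution $x=1/2+\sqrt\varepsilon\,y$, we have $u\to(1+12y^2)^{-1}$ and $|u|\le C(1+12y^2)^{-1}$. Since $n\varepsilon^{3/2}=1$, dominated convergence gives
\[
	-\log\E L_1^s\to\int_\R(1+12y^2)\,k_s\Big(\frac1{1+12y^2}\Big)dy<\infty.
\]
With $w=(1+u)^{1/4}$, we have $k_{3/4}(u)-k_{1/4}(u)=\frac12(w^2-1)(w-1)^2$, which is positive for $u>0$. The limits for $s=1/4$ and $s=3/4$ therefore differ, a contradiction.
\end{proof}

\end{document}
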